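\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}

\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\vt}{\vartheta}
\newcommand{\pd}{\partial}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant

\begin{document}

\title{Spectral determination of the stadium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A stadium is a rectangle with half-disks attached to two opposite sides. We prove that every stadium is determined by its Dirichlet spectrum among convex domains whose boundary is piecewise smooth or of class $C^{1,1}$. Stadiums minimize the inradius when the area and perimeter are fixed, and we show that the inradius of a convex $C^{1,1}$ domain is bounded by the position of any sufficiently strong singularity of its wave trace.
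\end{abstract}
\maketitle

\section{Introduction}

Let $0<\la_1<\la_2\leq\cdots$ be the eigenvalues of the problem
\[
\Delta u_k+\la_ku_k=0\quad\text{in }\Om\,,\qquad u_k|_{\pd\Om}=0\,,
\]
in a bounded planar domain~$\Om$. Kac~\cite{Kac} asked whether these numbers determine $\Om$ up to congruence. They do not in general~\cite{GWW}, but the known counterexamples are not convex.

Few concrete shapes are known to be audible. The disk is one, because the spectrum gives the area and the perimeter and the disk is the only extremizer of the isoperimetric inequality. Other extremal problems have produced the ovals of Marvizi and Melrose~\cite{MM} and of Watanabe~\cite{Watanabe}. Hezari and Zelditch~\cite{HZ} proved that nearly circular ellipses are determined among smooth domains, and Koval~\cite{Koval} obtained local uniqueness for almost every ellipse. Zelditch~\cite{Zelditch} treated generic analytic domains with a reflection symmetry, within that class. Enciso and G\'omez-Serrano~\cite{EGS} showed that regular and semi-regular polygons are determined among convex piecewise smooth domains with straight corners. Their idea is to adjoin a third spectral invariant to the area and the perimeter, so that the model becomes the only solution of a constrained isoperimetric problem.

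We use this idea to solve Kac's problem, in the convex class, for the Bunimovich stadium
\[
S_a:=\big\{q\in\RR^2:\ \dist\big(q,[-\tfrac a2,\tfrac a2]\times\{0\}\big)<1\big\}\,,\qquad a>0\,.
\]
Its billiard is ergodic and hyperbolic~\cite{Bunimovich}, and it is a standard model of quantum chaos (see e.g.~\cite{Hassell}). To our knowledge, no explicit domain with such a billiard was known to be spectrally determined, even locally.

\begin{theorem}\label{T.main}
Let $a>0$ and let $\Om$ be a bounded convex planar domain whose boundary is piecewise smooth or of class $C^{1,1}$. If $\Om$ and $S_a$ have the same Dirichlet spectrum, then they are congruent.
\end{theorem}

Here {\em piecewise smooth}\/ means that the boundary consists of finitely many arcs that are $C^\infty$ up to their endpoints. Corners are allowed and need not be straight. By scaling, the theorem covers all stadiums.

Let us describe the proof. The third quantity in the extremal problem is the inradius~$r(\Om)$. A convex domain with the area and perimeter of~$S_a$ has $r(\Om)\geq1$, with equality only for the stadium. The inradius is not a heat invariant. However, closed billiard trajectories have length at least $4r(\Om)$, while the stadium has a family of them of length~4. We therefore consider the spectral invariant
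\begin{equation}\label{I}
I_\Om(h):=\sum_k f(h\sqrt{\la_k})\,e^{-4i\sqrt{\la_k}}\,,\qquad h\to0^+\,,
\end{equation}
which measures the singularity of the wave trace at time~4. Here $f\geq0$ is smooth and $f(1)>0$. Throughout, $f$ is {\em narrow}\/, meaning that it is supported in a sufficiently small neighborhood of~1, which may depend on the domains involved.

\begin{theorem}\label{T.inradius}
If $\Om$ is convex and $C^{1,1}$ and $r(\Om)>1$, then $I_\Om(h)=O(h^{-7/5})$.
\end{theorem}

\begin{theorem}\label{T.stadium}
For every $a>0$,
\[
I_{S_a}(h)=\frac{a\,e^{-i\pi/4}}{\sqrt{2\pi^3}}\,h^{-3/2}\int_0^\infty f(\tau)\sqrt\tau\,d\tau+O(h^{-1.48})\,.
\]
\end{theorem}

The difficulty is that the stadium is only $C^{1,1}$, so the Poisson relation for smooth domains~\cite{MS,PS} applies neither to it nor to its competitors. Jumps of the curvature diffract waves, and the resulting closed orbits can be arbitrarily short. Theorem~\ref{T.inradius} says that their contribution is weak. The propagation of semiclassical measures in such domains~\cite{GL} only yields $o(h^{-2})$ bounds. We gain a power of~$h$ by doubling the domain and smoothing the metric at a small scale, a device used for instance by Smith and Sogge~\cite{SS}, and comparing the two spectra. The leading term in Theorem~\ref{T.stadium} is the bouncing ball contribution, familiar in the physics literature~\cite{Sieber}. The point there is to prove that the orbits through the four curvature jumps cannot cancel it.

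Section~\ref{S.min} contains the extremal problem. Theorems~\ref{T.inradius} and~\ref{T.stadium} are proved in Sections~\ref{S.inradius} and~\ref{S.stadium}. In Section~\ref{S.end} we rule out corners and conclude.

\section{Stadiums as minimizers}\label{S.min}

The following characterization is the equality case of Bonnesen's inequality~\cite{Osserman}. We recall its short proof.

\begin{proposition}\label{P.min}
If a convex domain $\Om$ has the same area and perimeter as~$S_a$, then $r(\Om)\geq1$. Equality holds only if $\Om$ is congruent to~$S_a$.
\end{proposition}

\begin{proof}
Write $r=r(\Om)$. Let $\Om_t$ be the set of points of $\overline\Om$ at distance at least~$t$ from the boundary, and let $D$ be the closed unit disk. Since $\Om_t+tD\subset\overline\Om$, we have $|\pd\Om_t|+2\pi t\leq|\pd\Om|$. Hence
\[
|\Om|=\int_0^r|\pd\Om_t|\,dt\leq r|\pd\Om|-\pi r^2\,.
\]
As $|\Om|=\pi+2a$ and $|\pd\Om|=2\pi+2a$, this reads $(r-1)(\pi r-\pi-2a)\leq0$, so $r\geq1$. If $r=1$, equality holds throughout. The perimeter is strictly monotone on convex bodies, so $\overline\Om=\Om_t+tD$ for all $t<1$, and thus $\overline\Om=\Om_1+D$. The convex set $\Om_1$ has empty interior, so it is a segment, and the perimeter shows that its length is~$a$.
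\end{proof}

The inradius is linked to the spectrum through closed trajectories. Let $\Om$ be convex and $C^1$, with outer normal~$\nu$.

\begin{defi}
A {\em trajectory}\/ is a unit speed Lipschitz curve $c$ in $\overline\Om$ whose velocity~$v$ has locally bounded variation and satisfies $dv=-\nu(c)\,dm$, where $m\geq0$ is a measure carried by the times at which $c\in\pd\Om$. It is {\em closed of length}\/~$T$ if it is $T$-periodic.
\end{defi}

For ordinary billiard orbits, the next bound is due to Ghomi~\cite{Ghomi}.

\begin{lemma}\label{L.4r}
A closed trajectory has length $T\geq4r(\Om)$. If equality holds, it runs back and forth once along a chord that is normal to the boundary at both ends.
\end{lemma}

\begin{proof}
Put the origin at the center of an inscribed disk, so that $c\cdot\nu\geq r(\Om)$ on the boundary. Integrating $d(c\cdot v)$ over a period gives
\[
T=\int c\cdot\nu\,dm\geq r(\Om)\int|dv|\,.
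\]
The variation of $v$ is at least the perimeter of the closed convex hull of its range. This hull is inscribed in the unit circle and contains the origin, because $\int v\,dt=0$. Its boundary therefore consists of arcs and of chords subtending angles $\alpha\leq\pi$. Since $2\sin\frac\alpha2\geq\frac2\pi\alpha$, its perimeter is at least~4, with equality only for a diameter. In the equality case $v$ takes two opposite values and jumps twice per period.
\end{proof}

\section{The wave trace and the inradius}\label{S.inradius}

If $P$ denotes $-h^2$ times a Laplacian, the sum~\eqref{I} equals $\Tr F(P)$, where $F(E):=f(\sqrt E)e^{-4i\sqrt E/h}$. With $U(t):=e^{-itP/h}$,
\begin{equation}\label{FT}
F(P)=\int\check F(t)\,U(t)\,dt\,,\qquad \check F(t):=\frac1{2\pi h}\int F(E)e^{itE/h}\,dE\,.
\end{equation}
We have $\check F=O(h^{-1})$. Integration by parts shows that $\check F=O(h^\infty\langle t\rangle^{-\infty})$ outside any given neighborhood of $t=2$, provided $f$ is narrow. As $F(P)$ has rank $O(h^{-2})$, errors of size $O(h^\infty)$ in operator norm will give errors of the same size in the traces.

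We start with two general lemmas.

\begin{lemma}\label{L.pert}
Let $N$ be a compact surface, either closed or with $C^{1,1}$ boundary and Dirichlet conditions. If $g_0,g_1$ range over a uniformly Lipschitz and uniformly positive family of metrics, then
\[
|I_{g_0}(h)-I_{g_1}(h)|\leq Ch^{-3}\|g_0-g_1\|_{L^1}\,.
\]
If both metrics are invariant under an involution, the same holds for the sums over the odd eigenfunctions.
\end{lemma}

\begin{proof}
Let $g_\tau$ be the linear interpolation, and let $u$ be a combination of its eigenfunctions with $\la_k\leq4h^{-2}$. The heat kernel bound gives $\|u\|_\infty+h^2\|\Delta u\|_\infty\leq Ch^{-1}\|u\|_2$. The $C^{1,\alpha}$ estimates \cite[\S8.11]{GT} on balls of radius~$h$ then give $\|\nabla u\|_\infty\leq Ch^{-2}\|u\|_2$. By duality,
\[
\sum_{\la_k\leq4h^{-2}}\big(|\nabla u_k|^2+\la_k|u_k|^2\big)\leq Ch^{-4}
\]
pointwise. In the orthonormal eigenbasis given by analytic perturbation theory,
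\[
|\pd_\tau\la_k|\leq C\int|g_1-g_0|\,\big(|\nabla u_k|^2+\la_k|u_k|^2\big)\,.
\]
Finally, each term of~\eqref{I} has derivative $O(h)$ with respect to~$\la_k$.
\end{proof}

The second lemma is a semiclassical variant of the minimal velocity estimates of Hunziker, Sigal and Soffer~\cite{HSS}. We write $\ad_AY=[A,Y]$.

\begin{lemma}\label{L.escape}
Let $P\geq0$ be self-adjoint with form norm $\|\cdot\|_1$, and let $\mu=h^\gamma$ with $0<\gamma\leq1$ fixed. Let $A=A_t$, $0\leq t\leq3$, be a bounded $C^1$ family of self-adjoint operators that preserve the form domain. Suppose that
\begin{equation}\label{ad}
|\langle(\ad_A^{k+1}P)u,u'\rangle|\leq C_kh\mu^k\|u\|_1\|u'\|_1\,,\qquad\|\ad_A^k\pd_tA\|\leq C_k\mu^k
\end{equation}
for all $k\geq0$, and that, for some bounded open interval~$J$,
\begin{equation}\label{sign}
\one_J(P)\Big(\pd_tA+\frac ih[P,A]\Big)\one_J(P)\leq0\,.
\end{equation}
Then, for $q\in C_c^\infty(J)$ and $c_1<c_2$,
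\[
\one(A_t\geq c_2)\,U(t)\,q(P)\,\one(A_0\leq c_1)=O(h^\infty)\,.
\]
\end{lemma}

\begin{proof}
The resolvent identity and the Helffer--Sj\"ostrand formula show that $\ad_A^{k+1}\chi(P)=O(h\mu^k)$ for all $\chi\in C_c^\infty(\RR)$. Choose $\chi$ real with $\chi(E)=E$ on~$J$. Then $Y:=\pd_tA+\frac ih[\chi(P),A]$ satisfies $\ad_A^kY=O(\mu^k)$ and $\one_J(P)Y\one_J(P)\leq0$.

Given a smooth function $m(\alpha,\alpha')$, cut it off far from the spectrum of~$A$ and set
\[
m\{Z\}:=\frac1{4\pi^2}\iint\widehat m(s,s')\,e^{isA}Ze^{is'A}\,ds\,ds'\,.
\]
We have $\|m\{Z\}\|\leq C_m\|Z\|$ and $((\alpha-\alpha')m)\{Z\}=m\{[A,Z]\}$. Therefore $m\{Y\}=O(\mu)$ if $m$ vanishes on the diagonal, and $m\{Y\}=O(h^\infty)$ if it vanishes near the diagonal.

Consider the functions $\phi(\alpha)=\int_{-\infty}^\alpha\psi^2$ with $\psi\in C_c^\infty((c_1,c_2))$ real and $\int\psi^2=1$. Given one of them, let $\phi_1$ be another that equals~1 near $\supp\phi$. If $\phi^{[1]}$ is the divided difference of~$\phi$, the function $m=\phi^{[1]}-\psi\otimes\psi$ vanishes on the diagonal and agrees with $m\,(\phi_1\otimes\phi_1)$ near it. Hence
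\[
\pd_t\phi(A)+\frac ih[\chi(P),\phi(A)]=\phi^{[1]}\{Y\}=\psi(A)Y\psi(A)+\phi_1(A)O(\mu)\phi_1(A)+O(h^\infty)\,.
\]
In the same way, if $q_1\in C_c^\infty(J)$ equals~1 on $\supp q$,
\[
[\psi(A),q_1(P)]=O(h)\phi_1(A)+O(h^\infty)\,.
\]
Let $u(t)=U(t)q(P)\one(A_0\leq c_1)u_0$ with $\|u_0\|=1$. Since $q_1(P)u=u$, the last two formulas and~\eqref{sign} give
\[
\frac d{dt}\langle\phi(A)u,u\rangle\leq C\mu\langle\phi_1(A)u,u\rangle+O(h^\infty)\,.
\]
At $t=0$ we have $\phi(A)u=O(h^\infty)$, because $\supp\phi$ is disjoint from $(-\infty,c_1]$. By induction, $\langle\phi(A)u,u\rangle=O(\mu^N)$ for all~$N$ and all~$\phi$.
\end{proof}

We will use symbols that lose a factor $\rho^{-1}$ with each derivative in position and $\ep^{-1}$ with each derivative in momentum, where $h/(\rho\ep)\leq\mu$. After rescaling, this is the usual calculus with small parameter~$\mu$. Composition, elliptic parametrices, functional calculus and the sharp G\aa rding inequality are therefore available \cite{DS}, \cite[\S\S18.4--18.6]{Hormander}. In particular, if the symbol of~$A$ is at most $c'<c$ near $\supp b$, then $\one(A\geq c)\Op(b)=O(h^\infty)$, and likewise with the inequalities reversed.

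Now let $\Om$ be convex and $C^{1,1}$. Let $\Gamma(s)$ be an arc-length parametrization of its boundary, with inner normal $n(s)$. Take an even mollifier $\psi_z$ of width~$z$ and define collar coordinates by
\[
(s,z)\mapsto(\Gamma*\psi_z)(s)+z\,(n*\psi_z)(s)\,,\qquad0\leq z<z_0\,.
\]
This map is $C^{1,1}$, its derivatives of order $k\geq2$ are $O(z^{2-k})$, and its $z$-derivative at $z=0$ is~$n$. Gluing two copies of $\overline\Om$ along the {\em seam}\/ $z=0$ gives a smooth closed surface~$M$ with an involution $\iota(s,z)=(s,-z)$. The mixed coefficient of the Euclidean metric vanishes on the seam, so the doubled metric~$g$ is Lipschitz. The Dirichlet eigenfunctions of~$\Om$ are the odd eigenfunctions of $(M,g)$.

Let $\rho:=h^{4/5}$. Mollify $g$ at scale~$\rho$ in the layer $|z|\leq\rho$, and interpolate with~$g$ by a cutoff in $z/\rho$. We obtain smooth $\iota$-invariant metrics~$g_h$, equal to~$g$ for $|z|\geq2\rho$, with
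\[
|g_h-g|\leq C\rho\,,\qquad|\pd^\alpha g_h|\leq C_\alpha\rho^{1-|\alpha|}\quad(|\alpha|\geq1)\,.
\]
Let $P:=-h^2\Delta_{g_h}$, acting on half-densities. Let $p:=|\xi|_{g_h}^2$ and $\Pi:=\frac12(1-\iota^*)$. As $\|g_h-g\|_{L^1}=O(\rho^2)$, Lemma~\ref{L.pert} gives
\begin{equation}\label{double}
I_\Om(h)=\Tr\Pi F(P)+O(h^{-7/5})\,.
\end{equation}

Let $\pi:X\to M$ be the bundle of cotangent directions, with an auxiliary smooth metric. Let $V_h$ and $V$ be the unit speed geodesic fields of $g_h$ and~$g$ on~$X$. They are bounded by a constant~$C_0$. The field $V$ is smooth off the seam, and $d\pi(V)$ is continuous everywhere. We call a $C_0$-Lipschitz curve $\zeta$ in~$X$ {\em admissible}\/ if $\frac d{dt}\pi(\zeta)=d\pi(V(\zeta))$ at all times and $\dot\zeta=V(\zeta)$ off the seam. Uniform limits of admissible curves are admissible.

\begin{lemma}\label{L.adm}
Admissible curves project to trajectories in~$\overline\Om$. If one of them joins $\omega$ to $\omega$ or to $\iota\omega$ in time~$T$, its projection is closed of length~$T$.
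\end{lemma}

\begin{proof}
The projection $c$ has unit speed and is straight off the boundary. At a transversal crossing of the seam it is reflected elastically. At a tangential contact its velocity is continuous and tangent to~$\pd\Om$. Near such a contact, $c$ is the graph of a function that lies above the convex function defining $\pd\Om$, and is locally affine where the two differ. This function has a local supporting line at every point, so it is convex. Hence $v$ has bounded variation and $dv$ is carried by the contact times. The nonatomic part of~$dv$ is orthogonal to~$v$, hence normal to the boundary, and it points inwards by convexity. For the last assertion, extend the curve periodically, using~$\iota$ if necessary, and apply the same argument.
\end{proof}

\begin{proposition}\label{P.prop}
Let $X_0\subset X$ and $X_1\subset[0,6]\times X$ be compact. Assume that no admissible curve with $\zeta(0)\in X_0$ has $(\tau,\zeta(\tau))\in X_1$ for any~$\tau$. Then there is an interval $J\ni1$ such that
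\[
\Op(b_1)U(t)q(P)\Op(b_0)=O(h^\infty)
\]
whenever $q\in C_c^\infty(J)$, the symbols $b_0,b_1$ are supported in $\frac12\leq p\leq2$, the directions of $\supp b_0$ lie in~$X_0$, and those of $\supp b_1$ lie in $\{\omega:(2t,\omega)\in X_1\}$.
\end{proposition}

\begin{proof}
Let $d(\omega)$ be the distance from $\pi(\omega)$ to the seam. For $W\in T_\omega X$ set
\[
\ell(\omega,W):=|d\pi(W-V(\omega))|+(|W|-C_0)_++d(\omega)\,|W-V(\omega)|\,.
\]
This function is continuous, and $\ell(\omega,V_h(\omega))\to0$ uniformly. Define
\[
G(\tau,\omega):=\inf\Big\{\dist(\zeta(0),X_0)+\int_0^\tau\ell(\zeta,\dot\zeta)\ :\ \zeta\text{ Lipschitz},\ \zeta(\tau)=\omega\Big\}\,.
\]
Since $|W|-C_0\leq\ell\leq C(1+|W|)$, the function $G$ is Lipschitz. Prolonging curves shows that $\pd_\tau G+WG\leq\ell(\cdot,W)$ for all~$W$, almost everywhere. Curves whose cost tends to zero subconverge uniformly to an admissible curve issuing from~$X_0$. So $G\geq c>0$ on~$X_1$, while $G(0,\cdot)=0$ on~$X_0$.

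Fix $\eta\ll c$. Mollifying in charts and using a partition of unity, we get a smooth function $G_1$ with $|G_1-G|\leq\eta$ and $\pd_\tau G_1+V_hG_1\leq\eta$ for small~$h$. Let $e(t,x,\xi):=\chi(x,\xi)G_1(2t,x,[\xi])$, where $\chi$ is a cutoff equal to~1 near $\frac12\leq p\leq2$. On $p=1$ the Hamiltonian field of~$p$ projects to $2V_h$, so
\[
\pd_te+\{p,e\}\leq2\eta+C|p-1|\leq3\eta+m\,(p-1)\,,
\]
where $m$ is $p-1$ times a large multiple of a cutoff.

Let $A_t:=\operatorname{Re}\Op(e)-4\eta t$. The bounds on~$g_h$ give~\eqref{ad} with $\mu=h/\rho$. By the sharp G\aa rding inequality,
\[
\pd_tA+\frac ih[P,A]\leq-\eta+\operatorname{Re}\big(\Op(m)(P-1)\big)+O(\mu)\,,
\]
so \eqref{sign} holds if $J$ is short. The symbol of $A_0$ is at most~$\eta$ on $\supp b_0$, and that of~$A_t$ is at least $c-13\eta$ on $\supp b_1$. Lemma~\ref{L.escape} now gives the result.
\end{proof}

Let $Z\subset X$ be the compact set of points $\omega$ that are joined to $\omega$ or to $\iota\omega$ by an admissible curve in time~4. We claim that, if $f$ is narrow,
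\begin{equation}\label{loc}
\Tr\Pi F(P)\Op(b)=O(h^\infty)
\end{equation}
for every fixed symbol $b$ of order~0 that vanishes near $Z\cap\{p=1\}$.

The part of $b$ supported away from $p=1$ is negligible by ellipticity. Split the rest into finitely many pieces~$b_i$ supported in small cones, and let $\tilde b_i$ be slightly larger cutoffs. If the cones are small, by compactness no admissible curve of duration close to~4 joins $\supp b_i$ to $\supp\tilde b_i$ or to its image under~$\iota$. Then~\eqref{FT} and Proposition~\ref{P.prop} give $\Op(\tilde b_i)\Pi F(P)\Op(b_i)=O(h^\infty)$. The claim follows from the cyclicity of the trace.

\begin{proof}[Proof of Theorem~\ref{T.inradius}]
If $r(\Om)>1$, then $Z$ is empty by Lemmas~\ref{L.4r} and~\ref{L.adm}. Take $b=1$ in~\eqref{loc} and use~\eqref{double}.
\end{proof}

\section{The wave trace of the stadium}\label{S.stadium}

Let $P_0$ be $-h^2\Delta$ on the strip $|y|<1$, with Dirichlet conditions. For $\theta\in C_c^\infty(\RR)$, separation of variables gives $\Tr\theta(x)F(P_0)=B(h)\int\theta$, where
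\[
B(h):=\frac1{2\pi h}\sum_{n\geq1}\int F\big(\si^2+(hn\pi/2)^2\big)\,d\si\,.
\]
The analogous term with $n=0$ is $O(h^\infty)$. Poisson summation and polar coordinates therefore yield
\[
B(h)=\frac1\pi\sum_{j\in\ZZ}\int_0^\infty f(h\tau)e^{-4i\tau}J_0(4j\tau)\,\tau\,d\tau+O(h^\infty)\,.
\]
Only the terms $j=\pm1$ are not negligible. The asymptotics of the Bessel function~$J_0$ give
\begin{equation}\label{B}
B(h)=\frac{e^{-i\pi/4}}{\sqrt{2\pi^3}}\,h^{-3/2}\int_0^\infty f(\tau)\sqrt\tau\,d\tau+O(h^{-1/2})\,.
\end{equation}

We first show that the stadium can be replaced by any convenient domain with the same curvature jumps. Let $\mathcal K_a$ be the class of convex $C^{1,1}$ domains with $S_a\subset\Om\subset\{|y|<1\}$ that coincide with~$S_a$ near the rectangle $[-\frac a2,\frac a2]\times[-1,1]$.

\begin{proposition}\label{P.local}
If $\Om\in\mathcal K_a$ and $\Om'\in\mathcal K_{a'}$, then
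\[
I_\Om(h)-aB(h)=I_{\Om'}(h)-a'B(h)+O(h^{-7/5})\,.
\]
\end{proposition}

\begin{proof}
The domain $\Om$ has inradius~1, and its width exceeds~2 in every direction except the vertical one. By Lemma~\ref{L.4r}, $Z$ consists of the vertical directions over the rectangle. The admissible curves issuing from~$Z$ are the bouncing ball orbits. By compactness, those issuing from a small neighborhood of~$Z$ stay close to their initial vertical chord up to time~6.

Let $\theta$ be a smooth $\iota$-invariant function on~$M$. We claim that, modulo $O(h^\infty)$, the trace $\Tr\Pi F(P)\theta$ depends only on $\theta$ and $g_h$ near the vertical chords of the rectangle that meet $\supp\theta$. By~\eqref{loc} we may replace $\theta$ by $\Op(b)$, with $b$ supported in a small neighborhood of $Z\cap\{p=1\}$ over $\supp\theta$. Let $\psi$ be a spatial cutoff equal to~1 near those chords. Proposition~\ref{P.prop} and ellipticity show that $(1-\psi)U(t)\Op(b)$ and $[P,\psi]U(t)\Op(b)$ are $O(h^\infty)$ for $0\leq t\leq3$. By Duhamel's formula, $\psi U(t)\Op(b)$ is then determined modulo $O(h^\infty)$ by the operator on $\supp\psi$. The claim follows from~\eqref{FT}.

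Take $\theta_0(x)\in C_c^\infty((-\frac a2,\frac a2))$ equal to~1 except near the endpoints, and set $\theta_\pm:=(1-\theta_0)\one_{\{\pm x>0\}}$. If the collar is thin, $g_h$ is the flat product metric near $\supp\theta_0$. Comparing with a long flat torus, which is the double of a periodic strip, we get
\[
\Tr\Pi F(P)\theta_0=B(h)\int\theta_0+O(h^\infty)\,.
\]
Choose the cutoffs for $\Om$ and $\Om'$ so that they are translates of each other near the endpoints, and use the same collar width and mollifiers. Then the contributions of $\theta_\pm$ agree for the two domains, and the integrals of~$\theta_0$ differ by $a-a'$. Conclude with~\eqref{double}.
\end{proof}

In view of~\eqref{B} and Proposition~\ref{P.local}, Theorem~\ref{T.stadium} is a consequence of the following.

\begin{proposition}\label{P.model}
There are $a_*>0$ and $K\in\mathcal K_{a_*}$ with $I_K(h)=a_*B(h)+O(h^{-1.48})$.
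\end{proposition}

\begin{proof}
We take for $K$ a long waveguide with nearly horizontal walls. Let $x_*$ be a large absolute constant, fixed below, and let $a_*:=2x_*$. Translate the right end of the flat sides to $x=0$. In the region $|x|\leq x_*$ we define $K$ by $|y|<b(x)$, where $b=1$ for $x\leq0$ and, for $x\geq0$,
\[
-b'(x)=s(x):=\int_0^x\chi(x'/s_0)\,(1-x'^2)^{-3/2}\,dx'\,.
\]
Here $\chi$ is nonincreasing, equal to~1 on $(-\infty,1]$ and to~0 on $[2,\infty)$, and $s_0\ll1/x_*$. Thus $b$ is concave and equals $\sqrt{1-x^2}$ for small $x>0$. We close up the domain smoothly and convexly beyond $x=x_*$, and complete it by symmetry.

Set $\beta:=b'/b$. We have $0\leq xs'\leq2s$, $s\leq3s_0$ and $s\leq1.1x$. It follows that $|\beta-x\beta'|\leq1.1|\beta|$ and $|\beta|\leq1.2x$. Hence
\begin{equation}\label{beta}
(\beta-x\beta')^2\leq2x|\beta|\qquad(0<x\leq x_*)\,.
\end{equation}

From now on $\rho:=h^{3/5}$. Let $K_h$ be the smooth domain obtained by replacing $b$ with $b+\chi(x/\rho)(1-b)$, and likewise at the left end. We keep the notation $b,\beta$ for the modified functions, so \eqref{beta} holds for $x\geq2\rho$. The domain $K_h$ is the image of~$K$ under a uniformly $C^{1,1}$ diffeomorphism that is the identity outside four disks of radius $O(\rho)$, and whose differential is $\mathrm{Id}+O(\rho)$. By Lemma~\ref{L.pert},
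\[
I_K(h)=I_{K_h}(h)+O(h^{-3}\rho^3)=I_{K_h}(h)+O(h^{-6/5})\,.
\]

Let $P$ now be the Dirichlet operator $-h^2\Delta$ on~$K_h$. Take a partition of unity $\theta_++\theta_-+\theta_0+\theta_\infty=1$ in the variable~$x$. Here $\theta_+$ equals~1 for $|x|\leq10$ and is supported in $|x|\leq20$, $\theta_-$ is its mirror image, $\theta_0$ lies between them, and $\theta_\infty$ covers the two ends. Up to negligible errors, $F(P)$ is a superposition of the operators $\cos t\sqrt{-\Delta}$ with $t$ close to~4. By finite propagation speed, $\Tr\theta F(P)$ only depends, modulo $O(h^\infty)$, on the part of the domain within distance~5 of $\supp\theta$. In particular, $\Tr\theta_0F(P)=B(h)\int\theta_0+O(h^\infty)$.

For $\theta_\infty$, we may replace $K_h$ by a fixed smooth convex domain with inradius larger than~1, obtained by bulging out its middle part. The Poisson relation for smooth domains~\cite{MS,PS} states that, for $t>0$, the distribution $\Tr\theta_\infty\cos t\sqrt{-\Delta}$ is smooth away from the lengths of closed generalized geodesics. These lengths are at least four times the inradius by Lemma~\ref{L.4r}, so $\Tr\theta_\infty F(P)=O(h^\infty)$. By symmetry, it only remains to prove that
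\begin{equation}\label{junction}
\Tr\theta_+F(P)=B(h)\int_{x<0}\theta_++O(h^{-1.48})\,.
\end{equation}

In the region $|x|\leq x_*$ we make the unitary substitution $u(x,y)=b^{-1/2}v(x,y/b)$. With $z:=y/b$, set $L:=h^2D_z^2$ and $\La:=zhD_z-\frac{ih}2$. Integration by parts gives $\La^2\leq L$ as forms on $H_0^1((-1,1))$. The operator $P$ becomes the Weyl quantization, in the variable $x$ alone, of the form-valued symbol
\[
p(x,\si)=(\si-\beta\La)^2+b^{-2}L\,.
\]
Notice that $L\leq p$ and $\si^2\leq2p$. Below, $\Op$ denotes this quantization. It is always composed with cutoffs to $|x|<x_*$, which only produce $O(h^\infty)$ errors.

Write $x+i\si=Re^{i\vt}$. The key fact is that the angle~$\vt$ is essentially monotone along the flow. Indeed, $\{p,\vt\}=-2Q/R^2$, where
\[
Q:=\tfrac12(\si\pd_\si+x\pd_x)p=\Big(\si-\frac{\beta+x\beta'}2\La\Big)^2-\frac{(\beta-x\beta')^2}4\La^2-x\beta b^{-2}L\,.
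\]
For $x\leq0$ we have $Q=\si^2$. For $x\geq2\rho$, \eqref{beta} shows that the last two terms add up to at least $\frac12x|\beta|L\geq cx^2L$, and the coefficient of $\La$ in the square is $O(x)$. For $0\leq x\leq2\rho$, both $\beta$ and $x\beta'$ are $O(\rho)$. Altogether,
\begin{equation}\label{Q}
Q\geq c\,(\si^2+x_+^2\,p)-C\rho^2p\,.
\end{equation}
Moreover, $|\beta|\leq C|x|$ and $|\beta'|\leq C$ with an absolute constant. So there is an absolute constant~$k$ such that
\begin{equation}\label{R}
\pm\{p,\log R\}\leq k(1+p)\,.
\end{equation}
We fix $x_*:=100e^{6k+2}$. We also put $\ep_0:=h^{0.26}$ and $w_1:=1/100$.

\begin{lemma}\label{L.cell}
There is $w>0$ with the following property. Let $\ep_0\leq\ep\leq50$ and $|\vt_0|\leq\pi-w_1$. Let $e$ be a scalar symbol, smooth at scale~$\ep$ and supported in $\frac\ep2\leq R\leq2\ep$, $|\vt-\vt_0|\leq\frac w2$. Then $\Tr F(P)\Op(e)=O(h^\infty)$, uniformly in $\ep$ and~$\vt_0$.
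\end{lemma}

\begin{proof}
Let $w\leq w_1/20$ and $w'\ll w$. We define a smooth function $\gamma_t(\vt)$ on the circle, for $0\leq t\leq3$, as follows. It rises from~0 to~1 on $[-\pi,-\pi+w']$, independently of~$t$ and with derivative $O(1/w')$. It then equals~1, falls to~0 on $[\vt_0+w-3wt,\vt_0+2w-3wt]$ with a profile that is translated in time, and vanishes from there to~$\pi$. Set
\[
H:=\chi\big(|\log(R/\ep)|-2kt\big)\,\gamma_t(\vt)\,.
\]
This symbol is smooth at scale~$\ep$ and is supported in $|x|<x_*$. There are three contributions to $\pd_tH+\{p,H\}$.

By~\eqref{R}, the radial factor contributes at least $k|\chi'|\gamma_t(1-p)$.

Where $\gamma_t$ rises we have $x<0$ and $Q/R^2=\sin^2\vt\leq w'^2$, so the contribution is at least $-Cw'$.

Where $\gamma_t$ falls, the contribution is $\chi|\gamma_t'|(2Q/R^2-3w)$, and $|\vt|\leq\pi-w_1/2$. Let $\alpha(\vt)\in[0,1]$ be a cutoff equal to~1 near~0 and supported in $|\vt|<\pi/4$. As $\rho/\ep\to0$, \eqref{Q} gives
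\[
2Q/R^2\geq c_1\big(1+\alpha\,(p-1)\big)-o(1)p
\]
on this range, with $c_1>0$ independent of~$w$. We fix $w\leq c_1/3$.

Adding up, there is a bounded scalar symbol~$m$, smooth at scale~$\ep$ and compactly supported, such that
\[
\pd_tH+\{p,H\}\geq m\,(p-1)-\big(Cw'+o(1)\big)(1+p)\,.
\]
Let $A_t:=1-\Op(H)-t/10$. The symbols involved lose at most $\rho^{-1}$ per derivative in~$x$ and $\ep^{-1}$ per derivative in~$\si$, and $h/(\rho\ep)\leq\mu:=h^{0.14}$. On the support of~$H$, the derivative $\pd_xp$ and the derivative $\pd_\si p$ are $O(\ep)(1+L)$. Hence \eqref{ad} holds, and $\frac ih[P,A]=-\Op(\{p,H\})+O(\mu)$ in the form norm.

After conjugation by $(1+L)^{-1/2}$, our symbols take values in bounded operators, for which the sharp G\aa rding inequality remains valid \cite[\S18.6]{Hormander}. We obtain
\[
\pd_tA+\frac ih[P,A]\leq-\frac1{10}-\operatorname{Re}\big(\Op(m)(P-1)\big)+\big(Cw'+o(1)\big)(1+P)\,.
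\]
Thus \eqref{sign} holds once $w'$, and then~$J$, are small, independently of $\ep$ and~$\vt_0$.

Let $\tilde e$ be a slightly larger cutoff than~$e$. Near $\supp\tilde e$, the symbol of~$A_0$ vanishes, and that of~$A_t$ is at least $0.7$ for $1.9\leq t\leq3$. Lemma~\ref{L.escape} and~\eqref{FT} give $\Op(\tilde e)F(P)\Op(e)=O(h^\infty)$, and the cyclicity of the trace concludes the proof.
\end{proof}

Let $\phi(\si)$ be a cutoff equal to~1 for $|\si|\leq3$ and supported in $|\si|\leq4$. Let $\alpha_-(\vt)$ be a cutoff equal to~1 for $|\vt|\geq\pi-w_1$ and supported in $|\vt|\geq\pi-2w_1$. We decompose $\theta_+=e_1+e_2+e_3+e_4$, with
\begin{align*}
e_1&:=\theta_+(1-\phi)\,,& e_2&:=\theta_+\phi\,\chi(R/\ep_0)\,,\\
e_3&:=\theta_+\phi\,\big(1-\chi(R/\ep_0)\big)(1-\alpha_-)\,,& e_4&:=\theta_+\phi\,\big(1-\chi(R/\ep_0)\big)\,\alpha_-\,.
\end{align*}

To estimate the first term, let $Y:=(1-\phi(hD_x))\theta_+$, and let $u$ be a normalized eigenfunction of~$P$ with eigenvalue $E\leq2$. Since $\si^2\leq2p$, the form $P-E$ is coercive on the range of~$Y$. Since $\beta$ and $b$ are uniformly Lipschitz, $[P,Y]=O(h)$ in the form norm. Therefore $\|Yu\|=O(h)$, and $e_1$ contributes $O(h^{-1})$ to the trace.

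For the second term, let $\tilde e_2$ be a slightly larger cutoff than~$e_2$. The operator $(1+L)^{1/2}$ is bounded on the spectral subspace $P\leq2$. So the contribution of~$e_2$ is at most a constant times
\[
\big\|\Op(\tilde e_2)\otimes(1+L)^{-1/2}\big\|_{\mathrm{HS}}^2\leq C\,\frac{\ep_0^2}h\cdot\frac1h=Ch^{-1.48}\,.
\]

The symbol $e_3$ is a sum of $O(\log\frac1h)$ symbols to which Lemma~\ref{L.cell} applies. It contributes $O(h^\infty)$.

Finally, split $e_4$ into dyadic pieces supported where $R\sim\ep$. The flow of the strip is $(x,\si)\mapsto(x+2t\si,\si)$. For $|t|\leq3$ it keeps the support of such a piece in $x\leq-c\ep$, where $P=P_0$. The propagator of~$P_0$ is the tensor product of $e^{-ithD_x^2}$ and $e^{-itL/h}$. Duhamel's formula with a cutoff in~$x$ thus allows us to replace $P$ by~$P_0$, and
\[
\Tr F(P)\Op(e_4)=\frac1{2\pi h}\sum_{n\geq1}\iint e_4(x,\si)\,F\big(\si^2+(hn\pi/2)^2\big)\,dx\,d\si+O(h^\infty)\,.
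\]
Let $\delta:=e_4-\theta_+\one_{\{x<0\}}$. The function $\delta\,\chi(|\si|/\ep_0)$ is supported in $R\leq C\ep_0$, so it contributes $O(h^{-2}\ep_0^2)$ to the right side. The rest of~$\delta$ is supported in $|\si|\geq\ep_0$ and is smooth in~$\si$ at scale~$\ep_0$. It contributes $O(h^\infty)$ by integration by parts in~$\si$, because $h/\ep_0^2=h^{0.48}$. This proves~\eqref{junction}, and with it the proposition.
\end{proof}

\section{Exclusion of corners and conclusion of the proof}\label{S.end}

To deal with piecewise smooth domains, we use the fact that corners are audible~\cite{LR,NRS}.

\begin{proposition}\label{P.corners}
A convex piecewise smooth domain with the same Dirichlet spectrum as~$S_a$ is of class $C^{1,1}$.
\end{proposition}

\begin{proof}
Consider a piecewise smooth domain whose arcs meet at interior angles $\theta_j\in(0,2\pi)$, the value $\pi$ being allowed. By~\cite{NRS}, the constant term in the small time expansion of its Dirichlet heat trace is
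\[
\frac1{12\pi}\int_{\pd\Om}\kappa\,ds+\sum_j\frac{\pi^2-\theta_j^2}{24\pi\theta_j}\,,
\]
where $\kappa$ is the curvature. For a convex domain $\int\kappa\,ds+\sum_j(\pi-\theta_j)=2\pi$, so this term equals
\[
\frac16+\sum_j\frac{(\pi-\theta_j)^2}{24\pi\theta_j}\,.
\]
Its value for the stadium is $\frac16$. Hence all the angles of an isospectral domain equal~$\pi$, and its boundary is $C^{1,1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.main}]
By Proposition~\ref{P.corners} we may assume that $\Om$ is $C^{1,1}$. The first two terms of the heat trace of a Lipschitz domain give its area and perimeter~\cite{Brown}, so these agree for $\Om$ and~$S_a$. Choose $f$ narrow enough for both domains. By Theorem~\ref{T.stadium}, $|I_\Om(h)|=|I_{S_a}(h)|\geq ch^{-3/2}$ for small~$h$. Theorem~\ref{T.inradius} then forces $r(\Om)\leq1$, and Proposition~\ref{P.min} shows that $\Om$ is congruent to~$S_a$.
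\end{proof}

\end{document}
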